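# Quantum ergodicity on large locally symmetric spaces and buildings of every type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove quantum ergodicity for joint eigenfunctions on compact locally symmetric spaces converging, in the Benjamini–Schramm sense, to an arbitrary symmetric space of non-compact type. We assume a uniform spectral gap and a mild condition on the thin part. This settles the types $E_6$, $E_8$, $F_4$, $G_2$ left open by Brumley, Marshall, Matz and Peterson. In every type we also remove their restrictions on the spectral window, allow differential and finite-propagation observables, and obtain off-diagonal estimates with a rate. The method extends to homogeneous vector bundles and to Bruhat–Tits buildings, and it gives a power saving in the level for Hecke–Maass cusp forms on $\mathrm{SL}_d$.

## 1. Introduction

Let $G=G_1\times\dots\times G_m$ be a product of connected non-compact simple real Lie groups with finite centre, let $K$ be a maximal compact subgroup, and let $X=G/K$. On a compact quotient $Y=\Gamma\backslash X$, consider the system
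$$\mathcal D\psi=\chi_\lambda(\mathcal D)\,\psi\qquad\text{for every invariant differential operator }\mathcal D .$$
Its solutions are the *Maass forms*, and $L^2(Y)$ has an orthonormal basis $(\psi_j)$ of them. The character $\chi_\lambda$ is indexed by a parameter $\lambda\in\mathfrak a^*_{\mathbb C}/W$, where $W$ is the Weyl group and $\dim\mathfrak a=r$ is the rank. A form is *tempered* if its parameter is real, and we then take the parameter in the closed Weyl chamber $\mathfrak a^*_+$. We ask whether most tempered forms equidistribute when $Y$ is large.

A toy case shows the mechanism. On $Y=\mathbb R/L\mathbb Z$, take $\psi_j(x)=L^{-1/2}e^{2\pi\mathrm ijx/L}$ and a set $Q$ of $N$ consecutive indices. This is a spectral window of width about $1/T$, where $T=L/N$. Expanding the squares gives
$$\frac1N\sum_{i,j\in Q}|\langle a\psi_i,\psi_j\rangle|^2=\int_Y \frac{\sin^2(\pi Ns/L)}{NL\sin^2(\pi s/L)}\left(\frac1L\int_Ya(x+s)\overline{a(x)}\,dx\right)ds .$$
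The weight is a probability density bounded by $1/T$. Hence the left side is small for large $T$ whenever the correlations of $a$ decay. On a circle they need not decay. On a locally symmetric space with a spectral gap they do, for every $a$ of mean zero.

### 1.1. Quantum ergodicity in the Benjamini–Schramm limit

Lattices are assumed to meet the centre of $G$ trivially. Put
$$\operatorname{InjRad}(x)=\tfrac12\min_{\gamma\ne1}d(x,\gamma x),\qquad Y_{\le R}=\{x\in Y:\operatorname{InjRad}(x)\le R\}.$$
A sequence $Y_n$ *Benjamini–Schramm converges* to $X$ if $\operatorname{Vol}((Y_n)_{\le R})/\operatorname{Vol}(Y_n)\to0$ for every $R$.

Quantum ergodicity in this limit was first proved for regular graphs by Anantharaman and Le Masson [AL]; see also [BLL]. Le Masson and Sahlsten [LS] treated hyperbolic surfaces, and Abért, Bergeron and Le Masson [ABL] treated all spaces of rank one. For surfaces, Hippi [Hi] obtained off-diagonal estimates, and Anantharaman and Saha [AS] allowed differential operators as observables. The study of higher rank began with Brumley and Matz [BM]. The following theorem repairs a gap in that paper and extends it considerably.

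**Theorem 1.1** (Brumley–Marshall–Matz–Peterson [BMMP]). *Let $G$ be centre-free, and let $\Gamma_n$ be torsion-free irreducible cocompact lattices. Assume that $Y_n$ Benjamini–Schramm converges to $X$, with injectivity radius bounded below. Assume that some simple factor, of reduced type $A$, $B$, $C$, $D$ or $E_7$, acts on $L^2_0(\Gamma_n\backslash G)$ with a uniform spectral gap. Let $\Omega\subset\mathfrak a^*$ be a compact $W$-invariant set with non-empty interior that avoids a certain finite union of hyperplanes. Then, for uniformly bounded functions $a_n$ of mean zero,*
$$\frac1{\#\{j:\lambda_j\in\Omega\}}\sum_{\lambda_j\in\Omega}|\langle a_n\psi_j,\psi_j\rangle|^2\longrightarrow0 .$$

The proof rests on nearly sharp bounds for the volumes of intersections of spherical shells. These are deduced from a combinatorial property of the root system, which is shown in [BMMP] to fail in types $E_6$, $E_8$, $F_4$ and $G_2$. The authors expect the theorem to remain true in those types. For Bruhat–Tits buildings of higher rank, the one case we know to have been treated is $\mathrm{PGL}_3$, by Peterson [Pe].

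### 1.2. Main result

Fix $D\ge1$, $S\ge0$ and an integer $k\ge0$. A *window* is a subset of $\mathfrak a^*_+$ of diameter at most $D$ that contains a ball of $\mathfrak a^*$ of radius $1/D$. We call the centre of such a ball the centre of the window. A window may touch the walls of the chamber.

Following [AS], an *observable* is a linear map $A$ from $C^\infty(X)$ to Borel functions on $X$ that commutes with $\Gamma$ and satisfies
$$|A\phi(x)|\le\|\phi\|_{C^k(B(x,S))}\qquad(x\in X).\tag{1.1}$$
Let $\varphi_{\lambda,x}$ be the spherical function of parameter $\lambda$ centred at $x$. Set
$$\langle A\rangle_\lambda=\frac1{\operatorname{Vol}(Y)}\int_Y(A\varphi_{\lambda,x})(x)\,dx,\qquad M_{ij}(A)=\langle A\psi_i,\psi_j\rangle-\mathbf 1_{i=j}\langle A\rangle_{\lambda_j}.$$
If $A$ is multiplication by a function, then $\langle A\rangle_\lambda$ is the mean of that function. Finally, let $\mathfrak n(x)=\#\{\gamma\in\Gamma:d(x,\gamma x)\le1\}$, and let $r_0$ be the smallest rank of a simple factor. Thus $r_0=r$ when $G$ is simple.

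**Framework.** Let $Y_n=\Gamma_n\backslash X$ be compact. The lattices may be reducible and may have torsion. We assume:

1. $Y_n$ Benjamini–Schramm converges to $X$.
2. The functions $\mathfrak n$ are uniformly integrable for the normalised volumes of the $Y_n$.
3. The first non-zero Laplace eigenvalue of $Y_n$ is at least some fixed $\eta>0$.

We choose any orthonormal basis of Maass forms on $Y_n$, and write $N(Y_n,\Omega)=\#\{j:\lambda_j\in\Omega\}$.

**Theorem 1.2.** *Assume (1)–(3). Let $\Omega_n$ be windows and $A_n$ observables, and suppose that one of the following holds:*

- *(a) the windows lie in the ball of radius $D$ about $0$;*
- *(b) the windows are arbitrary, and $A_n$ is multiplication by a function bounded by $1$.*

*Then*
$$\frac1{N(Y_n,\Omega_n)}\sum_{\lambda_j\in\Omega_n}\big|\langle A_n\psi_j,\psi_j\rangle-\langle A_n\rangle_{\lambda_j}\big|^2\longrightarrow0.\tag{1.2}$$
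*More precisely, there is a constant $C$ such that, for $T\ge1$ and $\tau\in\mathfrak a^*$ with $|\tau|\le D$,*
$$\limsup_{n\to\infty}\frac1{N(Y_n,\Omega_n)}\sum_{\lambda_j\in\Omega_n}\ \sum_{\substack{\lambda_i\in\mathfrak a^*_+\\|\lambda_i-\lambda_j-\tau|\le1/T}}|M_{ij}(A_n)|^2\le CT^{-r_0}.\tag{1.3}$$
*If the injectivity radius $R_n$ of $Y_n$ tends to infinity, the left side of (1.2) is $O(R_n^{-r_0})$.*

**Remark.** The hypotheses of Theorem 1.1 imply (1)–(3), since a lower bound on the injectivity radius makes $\mathfrak n$ bounded. We use (2) only to show that the forms in the window have, on average, mass $o(1)$ in $(Y_n)_{\le R}$. That statement is the case of (1.2) in which $A_n$ is the indicator of the thin part. Under (1) and (3), it is therefore necessary and sufficient for quantum ergodicity.

For simple groups of higher rank, the three assumptions come for free.

**Corollary 1.3.** *Let $G$ be simple and centre-free, of rank at least two. The conclusions of Theorem 1.2 hold for every sequence of torsion-free cocompact lattices whose covolumes tend to infinity.*

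### 1.3. Bundles, buildings and cusp forms

The next theorem covers two further settings.

- **(A)** $G$ is a simple real Lie group as above, and $G^+=G$. The operator $H=\nabla^*\nabla+\mathcal R$ acts on a homogeneous Hermitian vector bundle over $X$. Here $\nabla$ is the canonical connection and $\mathcal R$ is an invariant self-adjoint endomorphism.
- **(B)** $G$ is the group of points of a connected, absolutely almost simple, isotropic group over a non-archimedean local field. The subgroup $G^+$ is generated by the unipotent radicals of parabolic subgroups. We take $X=G/K$ with $K$ compact and open, and measure distances in the building from a point fixed by $K$. The operator $H$ on $\ell^2(X)$ is self-adjoint, $G$-invariant and of finite range.

We view sections as vector-valued functions on $\Gamma\backslash G$, and consider operators on sections of the form
$$A\phi(x)=\alpha(x)\phi(x)\qquad\text{or}\qquad A\phi(x)=\int_G\alpha(x,z)\phi(xz)\,dz,\tag{1.4}$$
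where $|\alpha|\le1$ and $z$ ranges over a fixed compact set. Let $\bar A$ be obtained by projecting the coefficients, as functions of $x$, onto the $G^+$-invariant functions. Let $L^2_0(\Gamma\backslash G)$ be the kernel of this projection. When $G=G^+$ and $A$ is multiplication by a scalar function, $\bar A$ is its mean.

**Theorem 1.4.** *In setting (A) or (B), let $\Gamma_n$ be cocompact lattices satisfying (1) and (2). Assume that $G^+$ has no almost invariant vectors in $\bigoplus_nL^2_0(\Gamma_n\backslash G)$. Let $I$ be a compact interval whose interior meets the spectrum of $H$ on $X$, and which contains no $L^2$-eigenvalue of $H$ on $X$. Then, for any orthonormal eigendata $(E_j,\psi_j)$ of $H$ on $Y_n$ and any $A_n$ as in (1.4),*
$$\frac1{\#\{j:E_j\in I\}}\sum_{E_j\in I}|\langle(A_n-\bar A_n)\psi_j,\psi_j\rangle|^2\longrightarrow0 .$$

**Remark.** In rank at least two, the gap assumption follows from property (T). Setting (A) includes the Hodge Laplacian on differential forms. In (B), suppose that $G$ is split, $K$ is hyperspecial and $H$ is not scalar. The Plancherel measure is then absolutely continuous on a torus [Ma], on which $H$ acts as a non-constant trigonometric polynomial. So $H$ has no eigenvalue on $X$, and $I$ may contain the whole spectrum. This extends the result of [Pe] to every type.

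For arithmetic quotients, the logarithmic rate can be replaced by a power. Let $\Gamma(q)\subset\mathrm{SL}_d(\mathbb Z)$ be the principal congruence subgroup of level $q$, and let $Y(q)$ be the corresponding non-compact quotient.

**Theorem 1.5.** *Fix $d\ge3$ and a window $\Omega$. Let $\psi_1,\dots,\psi_N$ be a maximal orthonormal family of Maass cusp forms on $Y(q)$ with parameters in $\Omega$. For all large $q$ and every $a\in L^\infty(Y(q))$ of mean zero,*
$$\frac1N\sum_{j=1}^N|\langle a\psi_j,\psi_j\rangle|^2\le C_{d,\Omega}\,(\log q)^{1-d}\,\|a\|_\infty^2 .$$
*If the $\psi_j$ are eigenfunctions of the spherical Hecke algebra of $\mathrm{SL}_d(\mathbb Q_p)$ for all $p\nmid q$, then $(\log q)^{1-d}$ can be replaced by $q^{-c}$, where $c=c(d)>0$.*

All these statements concern averages over a window. We make no claim about individual eigenfunctions.

### 1.4. Origin of the method

We take our starting point from [AS]. There, the Hilbert–Schmidt norm of a propagated observable is expressed through a non-radial convolution acting on mean-zero functions on $\Gamma\backslash G$. The convolution is then controlled by an $L^p$ norm, using Nevo's theorem [Ne] and the Kunze–Stein inequality. Intersections of balls play no role, which is what makes the idea usable in every type.

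We apply it with narrow spectral cut-offs in place of a time average. The convolution kernel becomes a product of two coefficients of the regular representation, and a second use of the Kunze–Stein inequality bounds its $L^p$ norm. The outcome is the trilinear inequality of Proposition 3.3.

The link between near-diagonal matrix elements and classical correlations is familiar from Zelditch's work [Ze]. Bordenave, Letrouit and Sabri [BLS] prove quantum mixing on Schreier graphs by trace computations in a related spirit. Integrals of three matrix coefficients also occur in the theory of triple products [Ic]. The amplifier of Section 5 is modelled on that of Iwaniec and Sarnak [IS].

## 2. Definitions and preliminary results

We identify functions on $Y$ with right $K$-invariant functions on $\Gamma\backslash G$, and write $V=\operatorname{Vol}(Y)$. Let $\pi$ be the representation of $G$ on $L^2(\Gamma\backslash G)$ by right translation, so that $\pi(f)\phi(x)=\int f(g)\phi(xg)\,dg$. Let $\mathsf L$ and $\mathsf R$ be the left and right regular representations on $L^2(G)$. Put $|g|=d(K,gK)$ and $B_T=\{g:|g|\le T\}$.

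**Notation.** Unless stated otherwise, the constants $C,c>0$ depend only on $G,\eta,D,S,k$.

### 2.1. Fourier analysis on the symmetric space

We recall some facts from [He, Chapter IV]. A function on $G$ is *radial* if it is bi-$K$-invariant. The spherical functions are
$$\varphi_\lambda(x)=\int e^{(\mathrm i\lambda+\rho)\langle x,b\rangle}\,db .$$
Here $b$ runs over the Furstenberg boundary, $\rho$ is the half-sum of the positive roots, and $\langle x,b\rangle\in\mathfrak a$ has norm at most $|x|$.

For radial $f$ put $\hat f(\lambda)=\int f\varphi_\lambda$. Then $\pi(f)$ acts on a Maass form of parameter $\lambda$ by the scalar $\hat f(\lambda)$. The inversion and Plancherel formulas read
$$f=\int_{\mathfrak a^*}\hat f(\lambda)\,\overline{\varphi_\lambda}\,\beta(\lambda)\,d\lambda,\qquad\|f\|_2^2=\int_{\mathfrak a^*}|\hat f|^2\beta\,d\lambda .$$
Let $\alpha$ run over the indivisible positive roots, and let $d_\alpha$ be the sum of the multiplicities of $\alpha$ and $2\alpha$. By the Gindikin–Karpelevich formula,
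$$\beta(\lambda)\asymp\tilde\beta(\lambda)\prod_\alpha\frac{\langle\lambda,\alpha\rangle^2}{(1+|\langle\lambda,\alpha\rangle|)^2},\qquad\text{where}\quad\tilde\beta(\lambda)=\prod_\alpha(1+|\langle\lambda,\alpha\rangle|)^{d_\alpha}.\tag{2.1}$$
The function $\tilde\beta$ is $W$-invariant and satisfies $\tilde\beta(\lambda)\le C\tilde\beta(\nu)(1+|\lambda-\nu|)^C$.

By the Paley–Wiener theorem, the transforms of smooth radial functions supported in $B_T$ are exactly the $W$-invariant Euclidean Fourier transforms of smooth functions supported in the ball of radius $T$ in $\mathfrak a$.

Every parameter in the spectrum of $L^2(Y)$ has a positive definite spherical function, and therefore satisfies
$$|\operatorname{Im}\lambda|\le|\rho|,\qquad\bar\lambda\in W\lambda.\tag{2.2}$$

The following estimate is needed only for windows that move to infinity. It is proved in Appendix A.

**Lemma 2.1.** *For $\varepsilon>0$ and $\lambda\in\mathfrak a^*$, we have $\int_G|\varphi_\lambda(g)|^2e^{-\varepsilon|g|}dg\le C_\varepsilon/\tilde\beta(\lambda)$.*

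### 2.2. Spectral cut-offs

Fix a function $h\ge0$ on $\mathfrak a^*$ that is at least $1$ on the ball of radius $2$ and is the Fourier transform of a smooth function supported in the unit ball. We choose it to be a product over the simple factors. For $\nu\in\mathfrak a^*$ and $T\ge1/(2D)$, set
$$h_\nu(\lambda)=\sum_{w\in W}h\big(T(w\lambda-\nu)\big).$$
Let $f_\nu$ be the radial function with $\hat f_\nu=h_\nu$, and let $F_\nu=f_\nu*f_\nu$. The function $f_\nu$ is supported in $B_T$ and satisfies $f_\nu(g^{-1})=\overline{f_\nu(g)}$.

On $\mathfrak a^*$ we have $0\le h_\nu\le C$, and $h_\nu(\lambda)\ge1$ when $|\lambda-\nu|\le2/T$. By (2.2),
$$\|\pi(f_\nu)\|\le Ce^{CT}.\tag{2.3}$$
Since $h$ decays rapidly, $\int h_\nu^2\tilde\beta^{\,t}\le CT^{-r}\tilde\beta(\nu)^t$ for $t=\frac12$ and $t=1$. With $t=1$, the Plancherel formula gives
$$\|f_\nu\|_2^2+\|F_\nu\|_2^2\le CT^{-r}\tilde\beta(\nu).\tag{2.4}$$
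With $t=\frac12$, the inversion formula, Minkowski's inequality and Lemma 2.1 give
$$\int_G|F_\nu(g)|^2e^{-\varepsilon|g|}dg\le C_\varepsilon\Big(\int h_\nu^2\tilde\beta^{1/2}\Big)^2\le C_\varepsilon T^{-2r}\tilde\beta(\nu).\tag{2.5}$$
The functions $f_\nu$, $F_\nu$ and $\tilde\beta$ are products over the simple factors. The bounds (2.4) and (2.5) hold on each factor $G_l$, with its rank $r_l$ in place of $r$.

### 2.3. Spectral gap and the Kunze–Stein inequality

A unitary representation is *tempered* if it is weakly contained in the regular representation. We use three theorems about a connected simple Lie group with finite centre.

- For $1\le p<2$, one has $\|f*f'\|_2\le C_p\|f\|_p\|f'\|_2$ [Co1]. By duality, every tempered representation $\sigma$ satisfies
$$\|\langle\sigma(\cdot)u,v\rangle\|_{L^q}\le C_q\|u\|\|v\|\qquad(q>2).\tag{2.6}$$
- If $\sigma$ is tempered and $u,v$ are $K$-fixed, then $|\langle\sigma(g)u,v\rangle|\le\varphi_0(g)\|u\|\|v\|$ [CHH]. Moreover $\varphi_0(g)\le Ce^{-c|g|}$.
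- A unitary representation without almost invariant vectors has a tempered tensor power [Co2, Mo]; see also [Ne].

**Lemma 2.2.** *Let $\Gamma$ be a lattice such that the Laplacian is at least $\eta$ on the mean-zero functions in $L^2(Y)$. There is an orthogonal $G$-invariant decomposition $L^2_0(\Gamma\backslash G)=\mathcal H_1\oplus\dots\oplus\mathcal H_m$ such that, for $u,v\in\mathcal H_l$,*
$$\|\langle\pi(\cdot)u,v\rangle\|_{L^{3\kappa}(G_l)}\le C\|u\|\|v\|.\tag{2.7}$$
*If $u$ and $v$ are also fixed by $K_l=K\cap G_l$, then*
$$|\langle\pi(s)u,v\rangle|\le Ce^{-\varepsilon|s|}\|u\|\|v\|\qquad(s\in G_l).\tag{2.8}$$
*The integer $\kappa\ge1$ and the constants $C,\varepsilon>0$ depend only on $G$ and $\eta$.*

*Proof.* Write $L^2_0(\Gamma\backslash G)$ as a direct integral of irreducible representations $\sigma_1\otimes\dots\otimes\sigma_m$. Let $e(\sigma_l)$ be the Laplace eigenvalue on the $K_l$-fixed line of $\sigma_l$, or $+\infty$ if there is no such line. By assumption, $\sum_le(\sigma_l)\ge\eta$ almost everywhere. Let $\mathcal H_l$ collect the constituents for which $l$ is the first index with $e(\sigma_l)\ge\eta/m$.

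The heat kernel of $G_l/K_l$ at time one is a probability density on $G_l$, and it acts on $\mathcal H_l$ with norm at most $e^{-\eta/m}$. Hence $G_l$ has no almost invariant vectors in $\mathcal H_l$, nor in the direct sum of these spaces over any sequence of such lattices. So $\mathcal H_l^{\otimes\kappa}$ is tempered for $G_l$, with $\kappa$ independent of $\Gamma$. Now apply the first two theorems to $u^{\otimes\kappa}$ and $v^{\otimes\kappa}$, taking $q=3$. ∎

### 2.4. Finite propagation and the thin part

Consider a bounded operator on $L^2(\Gamma\backslash G)$ of the form
$$B\phi(x)=\int_Gb(x,g)\phi(xg)\,dg,\qquad\text{and put}\qquad\|b\|^2=\int_{\Gamma\backslash G}\int_G|b(x,g)|^2\,dg\,dx .$$
We call $b$ the kernel of $B$. The next lemma holds for any lattice in any unimodular group.

**Lemma 2.3.** *Suppose that $b(x,g)=0$ for $g\notin\mathcal S$. Let $Z\subset\Gamma\backslash G$ be such that $g\mapsto xg$ is injective on $\mathcal S$ for every $x\notin Z$. For any two orthonormal families $(\phi_i)$ and $(\psi_j)$,*
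$$\sum_{i,j}|\langle B\phi_i,\psi_j\rangle|^2\le2\|b\|^2+2\|B\|^2\sum_j\int_Z|\psi_j|^2 .$$

*Proof.* Split $\langle B\phi_i,\psi_j\rangle=\langle\mathbf 1_{Z^c}B\phi_i,\psi_j\rangle+\langle\phi_i,B^*\mathbf 1_Z\psi_j\rangle$. For $x\notin Z$, injectivity and Bessel's inequality give $\sum_i|B\phi_i(x)|^2\le\int|b(x,g)|^2dg$. So the squares of the first terms sum to at most $\sum_i\|\mathbf 1_{Z^c}B\phi_i\|^2\le\|b\|^2$. The squares of the second terms sum to at most $\sum_j\|B^*\mathbf 1_Z\psi_j\|^2$. ∎

When $\mathcal S=B_R$, we may take $Z=Y_{\le R}$. To bound the second term, and to count eigenfunctions, we use a weak local Weyl law.

**Lemma 2.4.** *Let $\Omega$ be a window with centre $\nu$.*

- *(i) Every orthonormal family of Maass forms satisfies $\sum_{\lambda_j\in\Omega}|\psi_j(x)|^2\le C\tilde\beta(\nu)\,\mathfrak n(x)$.*
- *(ii) There is $T_0=T_0(G,D)$ with the following property. If $Y$ is compact, $(\psi_j)$ is a basis and $\operatorname{InjRad}(x)>T_0$, then $\sum_{\lambda_j\in\Omega}|\psi_j(x)|^2\ge c\tilde\beta(\nu)$.*

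*Proof.* For (i), take $T=1/(2D)$. Then $h_\nu\ge1$ on $\Omega$, and $f_\nu$ is supported in $B_{1/2}$. By Bessel's inequality, the sum is at most
$$\int_{\Gamma\backslash G}\Big|\sum_\gamma f_\nu(x^{-1}\gamma y)\Big|^2dy .$$
For each $y$, at most $\mathfrak n(x)$ terms are non-zero. So the integral is at most $\mathfrak n(x)\|f_\nu\|_2^2$, and (2.4) applies. Part (ii) is proved in Appendix B. ∎

## 3. Estimate on the quantum variance of a locally symmetric space

This section proves an estimate on a single quotient, which need not be compact.

**Theorem 3.1.** *Let $\Gamma$ be a lattice as in Lemma 2.2, and let $(\psi_j)$ be an orthonormal family of tempered Maass forms in $L^2(Y)$. Let $\Omega$ be a window with centre $\nu_0$ and $A$ an observable, as in case (a) or (b) of Theorem 1.2. For $T\ge1$ and $|\tau|\le D$,*
$$\sum_{\lambda_j\in\Omega}\ \sum_{|\lambda_i-\lambda_j-\tau|\le1/T}|M_{ij}(A)|^2\le\frac{C\tilde\beta(\nu_0)V}{T^{r_0}}+Ce^{CT}\sum_{\lambda_j\in\Omega}\int_{Y_{\le2T+S+1}}|\psi_j|^2 .$$

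The proof has four steps.

- (i) We replace $A$ by an operator $A_0$ whose coefficients are bounded and have mean zero on $\Gamma\backslash G$.
- (ii) We place such a coefficient between two convolutions, and write the squared norm of the resulting kernel as an integral of three matrix coefficients.
- (iii) We bound this integral by Hölder's inequality and the results of Subsection 2.3.
- (iv) We cut $\Omega$ into pieces of size $1/T$ and sum over them.

### 3.1. Reduction to coefficients of mean zero

In case (b), let $A_0$ be multiplication by the given function minus its mean.

In case (a), all the parameters involved lie in the ball of radius $2D+1$. Fix a smooth radial function $\chi$, supported in $B_1$, with $|\hat\chi|\ge1$ on that ball. Write $\chi^y(x)=\chi(x^{-1}y)$, so that $\pi(\chi)\phi=\int_G\chi^y\phi(y)\,dy$. By (1.1),
$$A\pi(\chi)\phi(x)=\int_G\alpha(x,z)\phi(xz)\,dz,\qquad\text{where}\quad\alpha(x,z)=(A\chi^{xz})(x).$$
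The function $\alpha$ is bounded by $C$, is left $\Gamma$-invariant in $x$, and vanishes for $|z|>S+1$. It also satisfies $\alpha(xu,zu')=\alpha(x,uz)$ for $u,u'\in K$. Its mean $\bar\alpha(z)=V^{-1}\int\alpha(x,z)\,dx$ is therefore radial, and
$$\int_G\bar\alpha\,\varphi_\lambda=\frac1V\int_Y\big(A\pi(\chi)\varphi_{\lambda,x}\big)(x)\,dx=\hat\chi(\lambda)\langle A\rangle_\lambda .$$
Set $\alpha_z=\alpha(\cdot,z)-\bar\alpha(z)$, and define
$$A_0=A\pi(\chi)-\pi(\bar\alpha)=\int_{B_{S+1}}\alpha_z\,\pi(z)\,dz.\tag{3.1}$$
Then $\langle A_0\psi_i,\psi_j\rangle=\hat\chi(\lambda_i)M_{ij}(A)$.

In both cases, $\|A_0\|\le C$ and $|M_{ij}(A)|\le|\langle A_0\psi_i,\psi_j\rangle|$.

### 3.2. An integral of three matrix coefficients

Let $f,f'\in C_c(G)$, and let $\alpha$ be a bounded function on $\Gamma\backslash G$. The operator $\pi(f)\,\alpha\,\pi(f')$ has the kernel
$$[f,\alpha,f'](x,g)=\int_Gf(u)\,\alpha(xu)\,f'(u^{-1}g)\,du .$$
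The following identity also holds in any unimodular group.

**Lemma 3.2.** *In $L^2(\Gamma\backslash G\times G)$,*
$$\big\langle[f_1,\alpha,f_1'],[f_2,\alpha,f_2']\big\rangle=\int_G\langle\mathsf R(s)f_1,f_2\rangle\,\langle\pi(s)\alpha,\alpha\rangle\,\langle\mathsf L(s)f_1',f_2'\rangle\,ds.\tag{3.2}$$

*Proof.* Integrate first in $x$ and $g$. The left side becomes
$$\iint f_1(u)\overline{f_2(v)}\,\langle\pi(u)\alpha,\pi(v)\alpha\rangle\,\langle\mathsf L(u)f_1',\mathsf L(v)f_2'\rangle\,du\,dv .$$
Substitute $u=vs$. By unitarity, the two inner products depend only on $s$. The integral over $v$ is $\int f_1(vs)\overline{f_2(v)}\,dv=\langle\mathsf R(s)f_1,f_2\rangle$. ∎

### 3.3. Square integrability of the kernel

**Proposition 3.3.** *If $G$ is simple and $\alpha$ has mean zero, then for all $f,f'\in C_c(G)$,*
$$\|[f,\alpha,f']\|\le C\|f\|_2\,\|\alpha\|_2\,\|f'\|_2 .$$

*Proof.* Define $q$ by $2/q+1/(3\kappa)=1$, and note that $q>2$. Apply Hölder's inequality to (3.2) with exponents $q,3\kappa,q$. The two outer factors are bounded by (2.6), and the middle one by (2.7). ∎

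For a product of simple groups, a given $\mathcal H_l$ provides decay along one factor only. This is enough for the cut-offs of Subsection 2.2.

**Proposition 3.4.** *Let $\alpha$ have mean zero, and let $\nu,\nu'\in\mathfrak a^*$ and $T\ge1$. For every $z\in G$,*
$$\|[f_\nu,\alpha,\mathsf L(z)f_{\nu'}]\|^2\le CT^{-r-r_0}\,\tilde\beta(\nu)\tilde\beta(\nu')\,\|\alpha\|_2^2.\tag{3.3}$$
*If $\alpha$ is $K$-invariant, then*
$$\|[f_\nu,\alpha,f_{\nu'}]\|^2\le CT^{-r-r_0}\big(\tilde\beta(\nu)\tilde\beta(\nu')\big)^{1/2}\|\alpha\|_2^2.\tag{3.4}$$

*Proof.* Let $\alpha^{(l)}$ be the component of $\alpha$ in $\mathcal H_l$. By (3.2), the left side of (3.3) is at most
$$\sum_l\int_G|F_\nu(s)|\,|\langle\pi(s)\alpha^{(l)},\alpha^{(l)}\rangle|\,|F_{\nu'}(z^{-1}sz)|\,ds .$$
Fix $l$, and write $G=G_l\times G'$ and $s=(s_l,s')$. The two outer factors split as products. Write accordingly $\tilde\beta(\nu)\tilde\beta(\nu')=P_lP'$, where $P_l,P'\ge1$.

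For fixed $s'$, the middle factor is the coefficient of $G_l$ attached to the vectors $\pi(s')\alpha^{(l)}$ and $\alpha^{(l)}$. Hölder's inequality as in Proposition 3.3, followed by (2.4) on $G_l$, bounds the integral over $G_l$ by
$$CT^{-2r_l}P_l\,\|\alpha^{(l)}\|_2^2 .$$
On $G'$ we use the Cauchy–Schwarz inequality and (2.4). Conjugation by $z$ preserves Haar measure, so this gives a factor $CT^{-(r-r_l)}P'^{1/2}$. The total power of $T$ is $-r-r_l\le-r-r_0$, which proves (3.3).

Now suppose that $\alpha$ is $K$-invariant and $z=1$. Both vectors above are then $K_l$-fixed. By (2.8), the Cauchy–Schwarz inequality and (2.5), the integral over $G_l$ is at most $CT^{-2r_l}P_l^{1/2}\|\alpha^{(l)}\|_2^2$. This proves (3.4). ∎

### 3.4. Estimating the quantum variance

*Proof of Theorem 3.1.* Partition $\Omega$ into at most $CT^r$ sets $Q$, each lying within distance $1/T$ of a point $\nu\in\Omega$. For each of them, put $\nu'=\nu+\tau$ and
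$$B=\pi(f_\nu)\,A_0\,\pi(f_{\nu'}).$$
If $\lambda_j\in Q$ and $|\lambda_i-\lambda_j-\tau|\le1/T$, then $h_\nu(\lambda_j)\ge1$ and $h_{\nu'}(\lambda_i)\ge1$. Hence
$$|M_{ij}(A)|\le h_\nu(\lambda_j)\,h_{\nu'}(\lambda_i)\,|\langle A_0\psi_i,\psi_j\rangle|=|\langle B\psi_i,\psi_j\rangle| .$$
The kernel $b$ of $B$ vanishes for $|g|>2T+S+1$, and $\|B\|\le Ce^{CT}$ by (2.3).

We claim that
$$\|b\|^2\le CT^{-r-r_0}\tilde\beta(\nu_0)V .$$
In case (b), this is (3.4), because $\tilde\beta(\nu)$ and $\tilde\beta(\nu')$ are at most $C\tilde\beta(\nu_0)$. In case (a), formula (3.1) gives $b=\int_{B_{S+1}}[f_\nu,\alpha_z,\mathsf L(z)f_{\nu'}]\,dz$. Here $\|\alpha_z\|_2^2\le CV$ and the values of $\tilde\beta$ are bounded, so the claim follows from Minkowski's inequality and (3.3).

Apply Lemma 2.3 to $B$, with $j$ restricted to $\lambda_j\in Q$, and sum over $Q$. ∎

## 4. Proof of the main theorem

### 4.1. Proof of Theorem 1.2

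Write $V_n=\operatorname{Vol}(Y_n)$, and let $\nu_n$ be the centre of $\Omega_n$. By (1), for large $n$ at least half of $Y_n$ has injectivity radius greater than $T_0$. Integrating Lemma 2.4(ii) gives
$$N(Y_n,\Omega_n)\ge c\tilde\beta(\nu_n)V_n .$$
By Theorem 3.1 and Lemma 2.4(i), the normalised sum in (1.3) is at most
$$CT^{-r_0}+\frac{Ce^{CT}}{V_n}\int_{(Y_n)_{\le2T+S+1}}\mathfrak n(x)\,dx .$$

*The limit $n\to\infty$.* For fixed $T$, the second term tends to zero by (1) and (2). This proves (1.3).

*The limit $T\to\infty$.* Take $\tau=0$ and keep only the terms $i=j$. Their sum does not depend on $T$, so (1.2) follows.

If $R_n\to\infty$, choose $T=(R_n-S-2)/2$. The second term is then zero, which gives the stated rate. ∎

### 4.2. Proof of Corollary 1.3

Assumption (3) follows from property (T). Assumption (1) follows from [ABB, Theorem 1.5], by which any sequence of pairwise non-conjugate lattices in $G$ gives Benjamini–Schramm convergence to $X$.

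It remains to check (2). By Margulis' theorem, $\Gamma_n$ is arithmetic. Let $d_n$ be the degree of its trace field. We use two known results, with constants depending only on $G$.

- Dobrowolski's lower bound for the Mahler measure [Do] implies that a torsion-free cocompact arithmetic lattice has injectivity radius at least $c\,d_n^{-C}$. See [Ge, §10] for the relation between translation lengths and Mahler measures.
- Frączyk, Hurtado and Raimbault [FHR] prove that the thin part of an arithmetic quotient has relative volume exponentially small in the degree. In particular, $\operatorname{Vol}((Y_n)_{\le1})\le Ce^{-cd_n}V_n$.

The first result and a packing argument give $\mathfrak n\le Cd_n^C$. Moreover $\mathfrak n=1$ outside $(Y_n)_{\le1}$. Therefore
$$\frac1{V_n}\int_{Y_n}\mathfrak n^2\le1+Cd_n^{C}e^{-cd_n}\le C,$$
which implies (2). ∎

### 4.3. Proof of Theorem 1.4

Here we use functions of $H$ in place of the cut-offs $f_\nu$.

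*Admissible functions.* In (B), the admissible functions are the real polynomials. In (A), fix $c_0$ so large that $\mathcal R+c_0\ge0$ and $I\subset[-c_0,\infty)$. Call $h$ admissible if $t\mapsto h(t^2-c_0)$ is a real Schwartz function with compactly supported Fourier transform.

In both settings, $h(H)=\pi(f_h)$ on every quotient, for a continuous compactly supported matrix-valued function $f_h$. In (A), this follows from the finite speed of propagation of the wave equation. Let $\mu$ be the spectral measure of $H$ on $X$ per unit volume. Its support is the spectrum, its atoms are the $L^2$-eigenvalues, it has polynomial growth, and
$$\|f_h\|_2^2=\int h^2\,d\mu .$$
Every smooth compactly supported function is a limit of admissible functions, both uniformly on $I\cup\operatorname{supp}\mu$ and in $L^2((1+E^2)\,d\mu(E))$.

*Counting.* The proof of Lemma 2.4(i) gives $\sum_{E_j\in I}|\psi_j(x)|^2\le C\mathfrak n(x)$. In (B), one applies it to the indicator of $K$.

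For the lower bound, take $E_0\in\operatorname{supp}\mu$ and $\delta>0$ with $[E_0-\delta,E_0+\delta]\subset I$. Choose an admissible $h$ such that $\int(\delta^2-(E-E_0)^2)h^2\,d\mu>0$. At a point $x$ of large injectivity radius, Parseval's identity for $h$ and for $(E-E_0)h$ shows that this integral equals
$$\sum_j\big(\delta^2-(E_j-E_0)^2\big)\,h(E_j)^2\,|\psi_j(x)|^2 .$$
Only terms with $E_j\in I$ can be positive. Integrating and using (1), we obtain $\#\{j:E_j\in I\}\ge cV_n$ for large $n$.

*Localisation.* Let $\varepsilon>0$. Since $\mu$ has no atom in $I$, we can cover $I$ by finitely many intervals $Q$ and find admissible functions $h_Q$ with $h_Q\ge1$ on $Q$, with $|h_Q|\le2$ on $\operatorname{supp}\mu$, and with
$$m_Q:=\int h_Q^2\,d\mu\le\varepsilon,\qquad\sum_Qm_Q\le4\mu(I)+1 .$$
Let $b_{Q,n}$ be the kernel of $h_Q(H)(A_n-\bar A_n)h_Q(H)$. By Lemma 2.3 and assumptions (1) and (2),
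$$\sum_{E_j\in I}|\langle(A_n-\bar A_n)\psi_j,\psi_j\rangle|^2\le2\sum_Q\|b_{Q,n}\|^2+o(V_n).\tag{4.1}$$

*Setting (A).* The coefficients of $A_n-\bar A_n$ have mean zero. Apply Proposition 3.3 to the matrix entries, together with Minkowski's inequality in $z$. This gives $\|b_{Q,n}\|^2\le Cm_Q^2V_n$. So (4.1) is at most $C\varepsilon V_n+o(V_n)$, and $\varepsilon$ is arbitrary.

*Setting (B).* On $K$-invariant functions, $A_n-\bar A_n$ is a sum $\sum_z\alpha_{n,z}\pi(z)$ over a fixed finite set. The coefficients lie in $L^2_0$, are uniformly bounded, and are invariant under a fixed open subgroup. It suffices to show that every subsequence has a further subsequence along which the conclusion holds. We may therefore assume that the limits
$$c_z(s)=\lim_{n\to\infty}V_n^{-1}\langle\pi(s)\alpha_{n,z},\alpha_{n,z}\rangle$$
exist locally uniformly.

Each $c_z$ is a coefficient of a representation weakly contained in $\bigoplus_nL_0^2(\Gamma_n\backslash G)$. This representation has no non-zero $G^+$-invariant vector. By the Howe–Moore theorem [HM], $c_z$ vanishes at infinity. Given $\varepsilon'>0$, choose a compact set $\mathcal K$ outside which every $|c_z|$ is at most $\varepsilon'$.

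In (3.2), each outer factor is bounded by $m_Q$ and has squared $L^2$ norm $\int h_Q^4\,d\mu\le4m_Q$. Splitting the integral between $\mathcal K$ and its complement gives
$$\limsup_{n\to\infty}V_n^{-1}\|b_{Q,n}\|^2\le C\operatorname{Vol}(\mathcal K)\,m_Q^2+C\varepsilon'm_Q .$$
The sum over $Q$ is at most $C(\varepsilon\operatorname{Vol}(\mathcal K)+\varepsilon')$. Let $\varepsilon\to0$, and then $\varepsilon'\to0$. ∎

## 5. Cusp forms of large level

We now prove Theorem 1.5. Here $G=\mathrm{SL}_d(\mathbb R)$, constants depend on $d$ and $\Omega$, and we normalise $\|a\|_\infty=1$. Fix a smooth compactly supported radial function $\chi$ whose transform is real on $\mathfrak a^*$ and at least $1$ on $\Omega$.

Finis, Lapid and Müller [FLM] prove the limit multiplicity property for $\Gamma(q)$. It says that the discrete spectrum in a bounded Jordan measurable set of tempered representations, counted with multiplicity and divided by $V$, tends to the Plancherel measure of that set. Tempered discrete spectrum is cuspidal [Wa]. Hence, for large $q$,
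$$N\ge cV.\tag{5.1}$$

### 5.1. Mass in the cusps

Let $\mathfrak S$ be a standard Siegel set with $G=\mathrm{SL}_d(\mathbb Z)\mathfrak S$. Its elements can be written $x=y\omega$, where $\omega$ lies in a fixed compact set and the Iwasawa component $y=\operatorname{diag}(y_1,\dots,y_d)$ satisfies $t_i:=y_i/y_{i+1}\ge\sqrt3/2$. Let $Z_\Theta\subset Y(q)$ be the image of $\mathrm{SL}_d(\mathbb Z)\{x\in\mathfrak S:y_1/y_d>\Theta\}$.

The next lemma is the classical argument for the decay of cusp forms, with the dependence on the level made explicit.

**Lemma 5.1.** *For $1\le\Theta\le q$, we have $\sum_{j=1}^N\int_{Z_\Theta}|\psi_j|^2\le CV\,\Theta^{-1}(\log q)^{d-1}$.*

*Proof.* The group $\Gamma(q)$ is normal in $\mathrm{SL}_d(\mathbb Z)$, of index at most $CV$. Translation by an element of $\mathrm{SL}_d(\mathbb Z)$ therefore gives another orthonormal family of cusp forms, and it suffices to work on $\mathfrak S$.

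If $\gamma\in\Gamma(q)$ and $y^{-1}\gamma y$ is bounded, then $|\gamma_{il}|\le Cy_i/y_l$. Each entry lies in a prescribed class modulo $q$. By Lemma 2.4(i), for $g$ in any fixed compact set,
$$\sum_j|\psi_j(yg)|^2\le C\prod_{i<l}\Big(1+\frac{y_i}{qy_l}\Big).\tag{5.2}$$

Let $t=t_{i_0}$ be the largest of the $t_i$, and suppose that $t\ge q$. Let $U$ be the abelian unipotent radical of the standard maximal parabolic subgroup indexed by $i_0$. The group $\Lambda=y^{-1}(U\cap\Gamma(q))y$ is a rectangular lattice in $U$ with spacings at most $Cq/t$. Let $v$ be its covolume. The function $g\mapsto\psi_j(yg)$ is left $\Lambda$-invariant, so
$$\hat\chi(\lambda_j)\,\psi_j(y\omega)=\int_{\Lambda\backslash G}\sum_{u\in\Lambda}\chi(\omega^{-1}ug)\,\psi_j(yg)\,dg .$$
The inner sum is a Riemann sum. It equals $v^{-1}\int_U\chi(\omega^{-1}ug)\,du$, up to an error $O(v^{-1}q/t)$ supported in $U\mathcal K$ for a fixed compact set $\mathcal K$. The main term is left $U$-invariant, so it contributes zero by cuspidality.

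For a suitable fixed compact set $\mathcal K'$, every point of $\Lambda\backslash U\mathcal K$ has at least $v^{-1}$ preimages in $\mathcal K'$. Therefore
$$|\psi_j(y\omega)|\le C\,\frac qt\int_{\mathcal K'}|\psi_j(yg)|\,dg .$$
By the Cauchy–Schwarz inequality, the bound (5.2) at $y\omega$ thus improves by a factor $\min(1,q/t)$.

Haar measure in the variable $y$ is $\prod_{i<l}(y_l/y_i)\prod_idt_i/t_i$. So the total mass in $Z_\Theta$ is at most
$$CV\int_{y_1/y_d>\Theta}\ \prod_{i<l}\Big(\frac{y_l}{y_i}+\frac1q\Big)\,\min\Big(1,\frac qt\Big)\prod_i\frac{dt_i}{t_i}.$$
Every factor of the first product is bounded, and the one with $(i,l)=(1,d)$ is at most $2/\Theta$. The remaining integral is $O((\log q)^{d-1})$. ∎

A non-trivial $\gamma\in\Gamma(q)$ satisfies $\|\gamma-1\|\ge q$. For $R\ge1$, it follows that $Y(q)_{\le R}\subset Z_\Theta$ with $\Theta=qe^{-CR}$. Property (T) provides the spectral gap, so Theorem 3.1 applies with $r_0=d-1$. Take $T$ to be a small multiple of $\log q$. By Lemma 5.1, the second term in Theorem 3.1 is then $O(Vq^{-1/2})$. With (5.1), this proves the first assertion of Theorem 1.5.

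### 5.2. Averaging over Hecke operators

Let $L=q^\delta$, where $0<\delta\le1/20$ will be chosen below. Let $\mathcal P$ be the set of primes in $[L,2L]$ that do not divide $q$. For large $q$ we have $|\mathcal P|\ge L^{1/2}$.

Put $G_p=\mathrm{SL}_d(\mathbb Q_p)$ and $K_p=\mathrm{SL}_d(\mathbb Z_p)$, with $\operatorname{Vol}(K_p)=1$. Let $\tilde G=G\times\prod_{p\in\mathcal P}G_p$, and let $\tilde\Gamma$ be the principal congruence subgroup of level $q$ in $\mathrm{SL}_d(\mathbb Z[1/p:p\in\mathcal P])$. By strong approximation,
$$\tilde\Gamma\backslash\tilde G\big/\textstyle\prod_pK_p=\Gamma(q)\backslash G,$$
and $L^2_0(\tilde\Gamma\backslash\tilde G)$ has no non-zero $G_p$-invariant vector. For such representations, Oh's uniform bound [Oh] gives
$$|\langle\pi(s)u,v\rangle|\le Cp^{-1/2}\|u\|\|v\|\qquad(s\in G_p\setminus K_p),\tag{5.3}$$
whenever $u$ and $v$ are $K_p$-fixed.

Let $\xi_p$ be the indicator of $K_p\operatorname{diag}(p,1,\dots,1,p^{-1})K_p$, normalised in $L^2(G_p)$. Let $\xi_p'=\xi_p*\xi_p-\mathbf 1_{K_p}$. Both functions are self-adjoint and vanish on $K_p$. By Macdonald's formula [Ma], the Satake transform of $\xi_p$ is a Laurent polynomial whose degree and coefficients are bounded independently of $p$. Hence $\xi_p$ and $\xi_p'$ have uniformly bounded norms, both as vectors in $L^2(G_p)$ and as convolution operators on it.

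For each of these $2|\mathcal P|$ functions $\xi$, let $f_\xi=\chi\otimes\xi$, with the indicator of $K_{p'}$ at every other prime $p'\in\mathcal P$. Define
$$B=\sum_\xi\pi(f_\xi)\,a\,\pi(f_\xi),\qquad\text{with kernel}\quad b=\sum_\xi[f_\xi,a,f_\xi].$$

*The diagonal terms.* If $\xi_p$ acts on $\psi_j$ by the real number $e$, then $\xi_p'$ acts by $e^2-1$. Since $e^2+(e^2-1)^2\ge3/4$, we get
$$|\langle B\psi_j,\psi_j\rangle|\ge\tfrac34|\mathcal P|\,|\langle a\psi_j,\psi_j\rangle|.\tag{5.4}$$

*The norm of the kernel.* Expand $\|b\|^2$ by Lemma 3.2. For each pair $\xi,\zeta$, the two outer factors in (3.2) have bounded $L^2$ norms, so the pair contributes at most $CV$. Suppose that $\xi$ belongs to $p$ and $\zeta$ to a different prime. The outer factors then vanish unless $s_p\notin K_p$, and (5.3) improves the contribution to $CL^{-1/2}V$. Hence
$$\|b\|^2\le C\big(|\mathcal P|+|\mathcal P|^2L^{-1/2}\big)V\le C|\mathcal P|^2L^{-1/2}V.\tag{5.5}$$

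*Injectivity.* Let $\mathcal S$ be the union of the sets $(\operatorname{supp}f_\xi)^2$, outside which $b(x,\cdot)$ vanishes. Suppose that $g\mapsto xg$ is not injective on $\mathcal S$. Since $\mathrm{SL}_d(\mathbb Z)$ normalises $\tilde\Gamma$, we may take $x\in\mathfrak S\times\prod_pK_p$. There is then $\gamma\ne1$ in $\tilde\Gamma$ with $x^{-1}\gamma x\in\mathcal S\mathcal S^{-1}$.

At the finite places, this shows that the entries of $\gamma$ have a common denominator at most $(2L)^8$. The congruence condition then gives $\|\gamma-1\|\ge q(2L)^{-8}$. At the real place, it gives $\|\gamma-1\|\le Cy_1/y_d$. For large $q$, it follows that $x$ lies above $Z_{\sqrt q}$.

*Conclusion.* We have $\|B\|\le\sum_\xi\|f_\xi\|_1^2\le CL^{C_d}$, with an exponent depending only on $d$. Combining Lemma 2.3, Lemma 5.1, (5.4) and (5.5), we obtain
$$\sum_{j=1}^N|\langle a\psi_j,\psi_j\rangle|^2\le CV\big(L^{-1/2}+L^{2C_d}q^{-1/2}(\log q)^{d-1}\big).$$
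Choose $\delta$ small in terms of $d$, and divide by (5.1). This completes the proof of Theorem 1.5. ∎

## Appendix A. Proof of Lemma 2.1

Let $\ell$ be the number of indivisible positive roots. By summation over annuli, it suffices to prove that, for $T\ge1$,
$$M:=\int_{B_T}|\varphi_\lambda|^2\le CT^{r+2\ell}/\tilde\beta(\lambda).$$
Let $u=\mathbf 1_{B_T}\overline{\varphi_\lambda}$. Then $\hat u(\lambda)=M$ and $\int|\hat u|^2\beta=M$. Set
$$\varpi(\mu)=\prod_\alpha\langle\mu,\alpha\rangle,\qquad\omega(\mu)=\prod_\alpha(1+|\langle\mu,\alpha\rangle|)^{d_\alpha-2},\qquad v=\varpi\hat u .$$
By (2.1), $\int|v|^2\omega\le CM$.

The formula for $\varphi_\lambda$ shows that $v$ is the Fourier transform of a distribution supported in the ball of radius $T$. Let $\phi$ be the suitably normalised Fourier transform of a bump function equal to $1$ near the unit ball. Then
$$v(z)=\int_{\mathfrak a^*}v(\mu)\,T^r\phi\big(T(z-\mu)\big)\,d\mu\qquad(z\in\mathfrak a^*_{\mathbb C}).$$
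The function $\phi$ decays rapidly on $\{|\operatorname{Im}z|\le1\}$, and $\omega(\lambda)\le C\omega(\mu)(1+|\lambda-\mu|)^C$. By the Cauchy–Schwarz inequality,
$$|v(z)|^2\le CT^rM/\omega(\lambda)\qquad\text{for }|z-\lambda|\le1/T .$$

Fix a regular unit vector $e\in\mathfrak a^*$. The polynomial $\zeta\mapsto\varpi(\lambda+\zeta e)$ has $\ell$ zeros. So some circle centred at $0$, of radius at most $1/T$, stays at distance at least $c/T$ from all of them. On this circle,
$$|\varpi(\lambda+\zeta e)|\ge cT^{-\ell}\prod_\alpha(1+|\langle\lambda,\alpha\rangle|).$$
The maximum principle, applied to $\zeta\mapsto\hat u(\lambda+\zeta e)$, now gives $M^2=|\hat u(\lambda)|^2\le CT^{r+2\ell}M/\tilde\beta(\lambda)$. ∎

## Appendix B. Proof of Lemma 2.4(ii)

The ball of radius $1/D$ about $\nu$ lies in the chamber, so $|w\nu-\nu|\ge2/D$ for $w\ne1$. For $\lambda\in\mathfrak a^*_{\mathbb C}$, put $\delta(\lambda)=\min_w|w\lambda-\nu|$.

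We first show that $\delta(\lambda_j)<1/D$ implies $\lambda_j\in\Omega$. Choose the representative with $|\lambda_j-\nu|<1/D$. By (2.2), $\bar\lambda_j=w\lambda_j$ for some $w$, and the triangle inequality gives $|w\nu-\nu|<2/D$. Thus $w=1$, so $\lambda_j$ is real and lies in $\Omega$.

For a unit vector $e\in\mathfrak a^*$, define
$$P_e(\lambda)=\frac{\prod_w\langle w\lambda-\nu,e\rangle}{\prod_{w\ne1}|w\nu-\nu|},\qquad\Phi(\lambda)=\int_{|e|=1}|P_e(\lambda)|^2\,de .$$
Each $P_e$ is a $W$-invariant polynomial. A product of non-zero complex linear forms does not vanish identically on the real sphere. By homogeneity and compactness,
$$\Phi(\lambda)\asymp\prod_w|w\lambda-\nu|^2\Big/\prod_{w\ne1}|w\nu-\nu|^2 .$$
If $|\lambda-\nu|=\delta(\lambda)$ and $w\ne1$, the ratio $|\lambda-w\nu|/|w\nu-\nu|$ lies between $1/2$ and $1+D\delta(\lambda)$. Consequently
$$c\,\delta(\lambda)^2\le\Phi(\lambda)\le C\,\delta(\lambda)^2(1+\delta(\lambda))^{2|W|}.$$

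Let $T\ge2D$, and suppose that $\operatorname{InjRad}(x)>T$. For every smooth radial $f$ supported in $B_T$, Parseval's identity gives $\sum_j|\hat f(\lambda_j)|^2|\psi_j(x)|^2=\|f\|_2^2$. By the Paley–Wiener theorem, this applies both to $\hat f=h_\nu$ and to $\hat f=P_eh_\nu$. Within distance $1/(2D)$ of $\nu$ we have $\beta\ge c\tilde\beta(\nu)$. Therefore
$$\sum_j|h_\nu(\lambda_j)|^2|\psi_j(x)|^2=\int h_\nu^2\,\beta\ge cT^{-r}\tilde\beta(\nu),$$
$$\sum_j\Phi(\lambda_j)\,|h_\nu(\lambda_j)|^2|\psi_j(x)|^2=\int\Phi\,h_\nu^2\,\beta\le CT^{-r-2}\tilde\beta(\nu).$$
We have $\Phi(\lambda_j)\ge c$ whenever $\lambda_j\notin\Omega$. For a large fixed $T=T_0$, those indices therefore contribute at most half of the first sum. Since $h_\nu\le C$ on $\Omega$, the lemma follows. ∎
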